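# Counting the hidden symmetries of a hyperbolic knot complement

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neumann and Reid's conjecture that only three hyperbolic knot complements have hidden symmetries is now known to be false. We show that a uniform restriction nevertheless holds for all knots. Every hyperbolic knot complement other than that of the figure-eight has at most 410 hidden symmetries, up to passing to finite covers. We then study the covers that produce hidden symmetries. Apart from an abelian part and a solvable part of bounded degree, such a cover has alternating monodromy once its degree is large. For knots with integral traces we determine the monodromy in every degree, up to a short list of small groups, and count the hidden symmetries exactly. We conclude with obstructions to building isospectral knot complements by Sunada's method.

## 1. Introduction

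An isometry between finite covers of a finite-volume hyperbolic 3-manifold $M$ is a *hidden symmetry* if it is not a lift of an isometry of $M$. We identify two hidden symmetries when they have a common lift to further finite covers. The *degree* of a hidden symmetry is the least degree of a cover on which it is defined.

By Margulis [Mar], $M$ has infinitely many hidden symmetries exactly when it is arithmetic. Among non-arithmetic manifolds the number is finite but unbounded. For instance, the cover corresponding to a non-central subgroup of order two in a finite quotient $G$ of $\pi_1M$ has at least $|G|/8$.

Complements of knots in $\mathbb S^3$ have long been expected to behave differently. Reid showed that only the figure-eight knot complement is arithmetic [Re]. Neumann and Reid showed that a knot complement has orientation-preserving hidden symmetries only if it covers an orbifold with a rigid cusp [NR, Proposition 9.1]. They conjectured that the figure-eight and the two dodecahedral knots are the only examples. Reid and Walsh verified this for two-bridge knots [RW]. Chesebro, DeBlois, Hoffman, Millichap, Mondal and Worden verified it for knots of small volume, and gave obstructions for families obtained by Dehn filling [CDHMMW]. DeBlois, Gharagozlou and Hoffman then found four counterexamples [DGH].

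This raises the question of what restriction on hidden symmetries is shared by all knots. Our first result gives one.

**Theorem 1.1.** *A hyperbolic knot complement other than that of the figure-eight has at most $410$ hidden symmetries. Each has degree at least $A/36$, where $A$ is the area of the maximal cusp torus.*

Our main results describe the covers to rigid-cusped orbifolds. Hoffman showed that a knot complement covering an orientable rigid-cusped orbifold also covers one with cusp $S^2(3,3,3)$ [H2, Theorems 1.1 and 1.2], so we concentrate on that cusp type. The *monodromy group* of a cover is the permutation group induced on a fiber. The cover is *primitive* if this group is.

**Theorem 1.2.** *There is an absolute constant $m_0$ with the following property. Every cover from a hyperbolic knot complement $M$ to an orientable orbifold $\mathcal O$ with cusp $S^2(3,3,3)$ factors as*
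$$M\to M'\to\mathcal O'\to\mathcal O,$$
*where:*

1. *$M\to M'$ is regular, with abelian deck group;*
2. *$\mathcal O'\to\mathcal O$ has degree at most $36$ and solvable monodromy group;*
3. *$M'\to\mathcal O'$ is primitive, and if its degree $m$ exceeds $m_0$ then its monodromy group is the alternating group $A_m$.*

We can say more when the knot group has integral traces. By Bass's theorem [Ba], this holds for every small knot.

**Theorem 1.3.** *Suppose in Theorem 1.2 that $M$ has integral traces. Then $\mathcal O'=\mathcal O$, and the monodromy group $G$ of $M'\to\mathcal O$ is $A_m$ unless one of the following holds:*

- *$m=6$ and $G=\mathrm{PSL}_2(5)$;*
- *$m=9$ and either $G\le\mathrm{AGL}_2(3)$ or $G=\mathrm{P\Gamma L}_2(8)$;*
- *$m=12$ and $G$ is the Mathieu group $M_{12}$.*

*If $M$ is not the figure-eight knot complement, then it has exactly one, two or four hidden symmetries.*

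The first exception occurs for the figure-eight knot; see Example 4.3.

Garoufalidis and Reid used Sunada's method [Su] to construct isospectral one-cusped hyperbolic 3-manifolds [GR]. That method needs irregular covers, so knots with hidden symmetries are the natural candidates for isospectral knot complements. Our last result excludes many of them. Sunada pairs are defined in Section 5.

**Theorem 1.4.** *A hyperbolic knot complement whose maximal cusp torus has area greater than $18{,}000$ belongs to no Sunada pair. A hyperbolic knot complement with integral traces forms no Sunada pair with another knot complement.*

These theorems do not decide which knots have hidden symmetries. In particular, they do not address the bounded-volume conjecture of [CDHMMW]. The constants are not sharp, and for knots with non-integral traces the monodromy in degrees $m\le m_0$ is left open.

The proofs start from an observation of Reid [Re] and Neumann–Reid [NR]: if a meridian acts trivially on a set, then so does the whole knot group. We apply it one orbit at a time, and combine it with the 6-theorem to bound matrix coefficients of equivariant operators. Lemmas 3.1 and 3.3 are versions of results of Hoffman [H1, H2]. The classification is modeled on that of monodromy groups of polynomials [Mü], with the cusp group in place of the inertia group at infinity. It uses the list of finite 2-transitive groups.

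Section 2 proves Theorem 1.1. Section 3 constructs the factorization and counts hidden symmetries for integral traces. Section 4 identifies the monodromy groups, and Section 5 treats Sunada pairs.

## 2. Cusps and coset actions

### 2.1. The action of the cusp group

Throughout, $M=\mathbb H^3/\Gamma$ is a hyperbolic knot complement and $\Pi$ is a discrete group of isometries containing $\Gamma$. We use the upper half-space model, normalized so that the maximal cusp of $M$ lifts to the horoball of height one at $\infty$.

Let $P$ be the stabilizer of $\infty$ in $\Pi$. Let $L\subset\mathbb C$ be its lattice of translations, and let $R=P/L$ be its group of linear parts. Write $T=\Gamma\cap P$, and let $\mu\in T$ be a meridian. For a lattice $S\subset\mathbb C$, write $\operatorname{area}(S)$ for the area of $\mathbb C/S$. Thus $A=\operatorname{area}(T)$. We use the following standard facts.

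- The group $\Gamma$ is generated by the $\Gamma$-conjugates of $\mu$.
- Since $M$ has one cusp, $\Pi=\Gamma P=P\Gamma$. So $\Pi$ and $\Gamma$ have the same horoball packing.
- That packing contains a horoball of Euclidean diameter one. Hence nonzero elements of $L$ have length at least one, and $\operatorname{area}(L)\ge\sqrt3/2$.
- By the 6-theorem of Agol and Lackenby [Ag, La], $|\mu|\le6$.
- We have $|R|\le12$, and $-1\in R$ if $|R|>8$.

**Definition 2.1.** A finite-index subgroup $H\le\Pi$ is *toral* if $P$ acts transitively on $\Pi/H$ and the group $T_H=H\cap P$ consists of translations and contains $\mu$.

The knot group $\Gamma$ is toral. If $H$ is toral, then $X=\Pi/H$ is a disjoint union of $L$-orbits
$$X_\rho\cong L/\rho T_H,\qquad\rho\in R.$$
The meridian fixes $X_\rho$ pointwise if $\mu\in\rho T_H$. Otherwise it has no fixed point in $X_\rho$, and we call $X_\rho$ *moved*.

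**Lemma 2.2.** *Let $H$ be toral. Every $\Gamma$-orbit in $\Pi/H$ with more than one point meets a moved $X_\rho$. If $X_\rho$ is moved, then $\rho\ne\pm1$ and*
$$\operatorname{area}(\mathbb Z\mu+\rho T_H)\le36.$$
*In particular, each cycle of $\mu$ on a moved $X_\rho$ has length at least $\operatorname{area}(T_H)/36$.*

*Proof.* If $\Gamma$ does not fix $y$, then some $\gamma\mu\gamma^{-1}$ with $\gamma\in\Gamma$ moves $y$. So $\mu$ moves $\gamma^{-1}y$.

If $X_\rho$ is moved, then $\rho\mu\ne\pm\mu$, because $\rho\mu\in\rho T_H$. The vectors $\mu$ and $\rho\mu$ have the same length, so they are linearly independent. Both lie in $\mathbb Z\mu+\rho T_H$, and they span a parallelogram of area at most $36$. Finally, the cycle length is $[\mathbb Z\mu+\rho T_H:\rho T_H]$. ∎

### 2.2. The universal bound

Let $C$ be the commensurator of $\Gamma$ in $\operatorname{Isom}(\mathbb H^3)$. Isometries between finite covers of $M$, up to common lifts, correspond to double cosets $\Gamma g\Gamma\subset C$. These are the $\Gamma$-orbits on $C/\Gamma$.

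The orbit of $g\Gamma$ has size $[\Gamma:\Gamma\cap g\Gamma g^{-1}]$. It is a single point exactly when $g$ normalizes $\Gamma$. Hidden symmetries are therefore the orbits with more than one point, and the degree is the size of the orbit.

*Proof of Theorem 1.1.* By [Re], $M$ is non-arithmetic. So $C$ is discrete by [Mar], and we may take $\Pi=C$.

By Lemma 2.2, each hidden symmetry contains a cycle of $\mu$ in a moved $X_\rho$. This gives the bound on its degree. The number of cycles of $\mu$ in a moved $X_\rho$ is
$$[L:\mathbb Z\mu+\rho T]\le\frac{36}{\sqrt3/2}<42.$$
At most ten of the $X_\rho$ are moved, so there are at most $410$ hidden symmetries. ∎

### 2.3. Matrix coefficients

For a finite set $X$, give $\mathbb C[X]$ the inner product in which the point masses $\delta_x$ are orthonormal.

**Lemma 2.3.** *Let $H$ and $H^*$ be toral, with $\Gamma\le H$ and $\operatorname{area}(T_H)=\operatorname{area}(T_{H^*})=a$. Let $\Theta\colon\mathbb C[\Pi/H]\to\mathbb C[\Pi/H^*]$ be $\Pi$-equivariant, with operator norm at most one. If $x$ is the identity coset and $y\in\Pi/H^*$ is not fixed by $\Gamma$, then*
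$$|\langle\Theta\delta_x,\delta_y\rangle|\le36/a.$$

*Proof.* The function $f=\Theta\delta_x$ is $\Gamma$-invariant. By Lemma 2.2 we may assume that $y$ lies in a moved $L$-orbit, say with stabilizer $\rho T_{H^*}$. Put $J=T_H+\rho T_{H^*}$. Then $\operatorname{area}(J)\le36$.

Now $f$ is invariant under $T_H$, the point $y$ is fixed by $\rho T_{H^*}$, and $L$ is abelian. Hence $f$ is constant on $Jy$. Let $E$ denote averaging over $J$. It is an orthogonal projection commuting with $\Theta$, so
$$|f(y)|=|\langle\Theta E\delta_x,E\delta_y\rangle|\le|Jx|^{-1/2}\,|Jy|^{-1/2}.$$
Both orbits have size $a/\operatorname{area}(J)\ge a/36$. ∎

## 3. Covers of rigid-cusped orbifolds

In this section and the next, $\Pi=\pi_1^{orb}(\mathcal O)$ is orientation-preserving and $R=\langle\omega\rangle$, where $\omega=e^{2\pi i/3}$. We write $X_j$ for $X_{\omega^j}$, with indices modulo $3$.

### 3.1. The factorization

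**Lemma 3.1.** *Suppose $\Gamma\le H\le\Pi$ and $H\cap P\le L$. Then $\Gamma$ is normal in $H$ with abelian quotient. Moreover, no rotation in $P$ of order three normalizes $H$.*

*Proof.* The abelian group $T_H$ acts transitively on $H/\Gamma$, and $\mu$ fixes a point. So $\mu$ acts trivially, and hence so does $\Gamma$. Thus $\Gamma$ is normal, with quotient $T_H/T$.

The underlying space of $\mathbb H^3/H$ is an orientable 3-manifold with a single torus end. By duality, the kernel of $T_H\otimes\mathbb Q\to H_1(H;\mathbb Q)$ is a line. A rotation of order three normalizing $H$ would preserve that line, which is impossible. ∎

Choose $\Delta$ minimal among the groups between $\Gamma$ and $\Pi$ that contain a nontrivial rotation fixing $\infty$. Let $\Gamma'$ be the normalizer of $\Gamma$ in $\Delta$. Put
$$M'=\mathbb H^3/\Gamma',\qquad\mathcal O'=\mathbb H^3/\Delta,\qquad\Omega=\Delta/\Gamma',\qquad m=|\Omega|.$$

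**Proposition 3.2.** *Statements (1) and (2) of Theorem 1.2 hold. Moreover:*

1. *$\Gamma'$ is toral in $\Delta$, and $\Delta$ acts primitively on $\Omega$ by even permutations.*
2. *$\Omega=\Omega_0\sqcup\Omega_1\sqcup\Omega_2$ with $|\Omega_j|=n=m/3\ge2$, and the fixed set of $\mu$ is exactly $\Omega_0$.*
3. *The identity coset is the only point of $\Omega$ fixed by $\Gamma$.*

*Proof.* By Lemma 3.1 applied to $\Gamma$, the group $\Gamma'$ contains no nontrivial rotation fixing $\infty$. So it is toral, and $\Gamma'/\Gamma$ is abelian.

By minimality of $\Delta$ and Lemma 3.1, every proper subgroup of $\Delta$ containing $\Gamma$ lies in $\Gamma'$. Thus $\Gamma'$ is maximal, and the action is primitive. The group $\Delta$ is generated by conjugates of $\Delta\cap P$, which is generated by elements of order three. So $\Delta$ acts by even permutations.

Write $T'=T_{\Gamma'}$. If $\mu$ lay in $\omega T'$ or $\omega^2T'$, then $T'$ would contain $\mathbb Z[\omega]\mu$. Then $\mu$, and hence $\Gamma$, would act trivially on $\Omega$. The kernel of the action would contradict Lemma 3.1. This proves (2).

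If $\Gamma$ fixes $g\Gamma'$, then $g\Gamma'g^{-1}$ is a proper subgroup containing $\Gamma$, so it equals $\Gamma'$. Since $\Gamma'$ is maximal and not normal, $g\in\Gamma'$. This proves (3).

Finally, $L_\Delta=\Delta\cap L$ is a $\mathbb Z[\omega]$-module containing $\mu$. Therefore
$$[\Pi:\Delta]=[L:L_\Delta]\le[L:\mathbb Z[\omega]\mu]\le|\mu|^2\le36.$$
The subgroup $L_\Delta$ is normal in $P$, and $P$ is transitive on $\Pi/\Delta$. So $\mu$, and hence $\Gamma$, acts trivially on $\Pi/\Delta$. The monodromy group of $\mathcal O'\to\mathcal O$ is thus a quotient of the solvable group $P$. ∎

### 3.2. Integral traces

**Lemma 3.3.** *Suppose $\Gamma$ has integral traces. Then $L=\mathbb Z[\omega]\mu$. The same holds for any discrete group containing $\Pi$.*

*Proof.* Let $t$ be a translation in such a group. Its translation lattice is invariant under $\omega$, so $t/\mu\in\mathbb Q(\omega)$. Conjugation by upper triangular matrices does not change this ratio. We may therefore assume that $\Gamma\le\mathrm{PSL}_2(F)$ for a number field $F$ containing $\omega$. Fix a finite place $v$ of $F$.

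Since $\Gamma$ is non-elementary with integral traces, it is conjugate into $\mathrm{PSL}_2(\mathcal O_v)$; see [MR, §5.2]. By the Iwasawa decomposition, we may take the conjugating matrix to be upper triangular. After a further diagonal conjugation, some $\gamma\in\Gamma$ has lower left entry $c$ a unit. Then $\Gamma$ is nontrivial modulo $v$, so $\mu$ is too. That is, $\mu$ is translation by a unit.

A power of $\gamma t$ lies in $\Gamma$, so $\operatorname{tr}(\gamma t)=\operatorname{tr}\gamma+ct$ is integral. Hence $t/\mu$ is integral at $v$. This holds for every $v$, so $t/\mu\in\mathbb Z[\omega]$. ∎

If $L=\mathbb Z[\omega]\mu$, then $L_\Delta=L$, so $\Delta=\Pi$ and $\mathcal O'=\mathcal O$.

**Proposition 3.4.** *Let $\Gamma,\Gamma^*\le\Pi$ be knot groups, possibly equal, whose meridians each generate $L$ as a $\mathbb Z[\omega]$-module. Then $\Gamma$ has exactly one orbit with more than one point on $X^*=\Pi/\Gamma^*$.*

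*Proof.* Let $\Omega$ and $\Omega^*$ be the primitive $\Pi$-sets given by Proposition 3.2 for the two groups. After conjugating $\Gamma^*$ by an element of $P$, its meridian is $\pm\mu$.

For $j=1,2$ we have $L=\mathbb Z\mu+\mathbb Z\omega^j\mu$. So $\mu$ acts as a single nontrivial cycle on each of $X_j^*$, $\Omega_j^*$ and $\Omega_j$. It fixes $X_0^*$. By Lemma 2.2, it suffices to show that $X_1^*$ and $X_2^*$ lie in one $\Gamma$-orbit.

We first note that $\Pi$ is transitive on two-element subsets of $\Omega$. By Proposition 3.2(3) and Lemma 2.2, any ordered pair of distinct points can be moved into $\Omega_0\times\Omega_1$ or $\Omega_0\times\Omega_2$. Each of these products is a single $L$-orbit. A rotation carries the second to $\Omega_1\times\Omega_0$, which proves the claim.

Suppose now that $X_1^*$ and $X_2^*$ lie in different $\Gamma$-orbits. Since $X_j^*$ is the full preimage of $\Omega_j^*$, the set $B=\Gamma\cdot\Omega_1^*$ misses $\Omega_2^*$. It is invariant under $\Gamma'=T'\Gamma$, because $T'$ normalizes $\Gamma$ and preserves $\Omega_1^*$. So we may define $B_x=gB$ for $x=g\Gamma'\in\Omega$. Applying elements of $P$ gives
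$$B_x\supset\Omega^*_{j+1}\quad\text{and}\quad B_x\cap\Omega^*_{j+2}=\emptyset\qquad\text{for }x\in\Omega_j.$$

By the claim, $|B_x\cap B_y|$ takes a single value $s$ over all pairs $x\ne y$. Put $n^*=|\Omega_j^*|$. Taking $x,y\in\Omega_0$ gives $s\ge n^*$. Taking $x\in\Omega_0$ and $y\in\Omega_1$ gives $B_x\cap B_y\subset\Omega_1^*$. Hence $s=n^*$, and $B_y=\Omega_1^*\cup\Omega_2^*$ for every $y\in\Omega_1$. Two distinct points of $\Omega_1$ then give $s=2n^*$, a contradiction. ∎

**Corollary 3.5.** *Suppose $\Gamma$ has integral traces.*

1. *$\Pi$ acts 2-transitively on $\Omega$.*
2. *Suppose $\Gamma$ is non-arithmetic, with commensurator $C$. Then $[C:\Pi]\in\{1,2,4\}$. For every knot group $\Gamma^*\le C$, exactly $[C:\Pi]$ orbits of $\Gamma$ on $C/\Gamma^*$ have more than one point.*

*Proof.* For (1), take $\Gamma^*=\Gamma$ in Proposition 3.4 and project to $\Omega$. By Proposition 3.2(3), $\Gamma$ is transitive on the complement of the identity coset.

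For (2), let $P_C$ be the stabilizer of $\infty$ in $C$. By Lemma 3.3, $P$ consists of all elements of $P_C$ with linear part in $\langle\omega\rangle$. So $P$ is normal in $P_C$, of index $1$, $2$ or $4$.

Since $C=\Gamma P_C$, the $C$-conjugates of $P$ are its $\Gamma$-conjugates, and these generate $\Pi$. Thus $\Pi$ is normal in $C$, has the same index, and contains every parabolic element of $C$. In particular, it contains every knot group in $C$.

As a $\Pi$-set, $C/\Gamma^*$ is therefore a union of $[C:\Pi]$ sets of the form $\Pi/g\Gamma^*g^{-1}$. Integrality of traces is a commensurability invariant, so Lemma 3.3 and Proposition 3.4 apply to each of them. ∎

Taking $\Gamma^*=\Gamma$ in (2) proves the last assertion of Theorem 1.3.

## 4. Monodromy

Let $G$ be the permutation group that $\Delta$ induces on $\Omega$. By Proposition 3.2, $G$ is a primitive subgroup of $A_m$, and $\mu$ fixes exactly one third of the points.

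We have $\operatorname{area}(T')\ge n\sqrt3/2$, so
$$36/\operatorname{area}(T')\le72\sqrt3/m<125/m.\tag{4.1}$$
By Lemma 2.2, the image of $\mu$ has order greater than $m/125$. Also, $\Gamma$ has at most $124$ orbits on $\Omega$ other than the identity coset.

### 4.1. Double transitivity in large degree

**Proposition 4.1.** *If $m>\binom{31374}{124}$, then $G$ is 2-transitive.*

*Proof.* Suppose not. Then the orthogonal complement of the constants in $\mathbb C[\Omega]$ is reducible. So it contains a nontrivial irreducible subrepresentation $V$ of dimension $D\le m/2$. Let $Q$ be the orthogonal projection onto $V$, and put $v_x=Q\delta_x$ and $p=D/m$. By transitivity, $\langle v_x,\delta_x\rangle=\|v_x\|^2=p$ for all $x$.

Apply Lemma 2.3 in the group $\Delta$, with $H=H^*=\Gamma'$ and $\Theta=Q$. By (4.1) and Proposition 3.2(3), we get $|\langle v_x,\delta_y\rangle|\le125/m$ whenever $y\ne x$. Hence
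$$p=\sum_y|\langle v_x,\delta_y\rangle|^2\le p^2+125^2/m.$$
Since $p\le1/2$, this gives $D\le2\cdot125^2=31250$.

We finish with the polynomial method for few-distance sets [DGS]. The relation $v_x=v_y$ is $G$-invariant, and $V$ is nontrivial. By primitivity, the vectors $v_x$ are distinct. They have equal norms, so the set
$$S=\{\langle v_y,v_x\rangle:x\ne y\}$$
does not contain $p$. Our bound on the number of $\Gamma$-orbits gives $|S|\le124$.

The polynomial $F_x(w)=\prod_{s\in S}(\langle w,v_x\rangle-s)$ on $V$ vanishes at $v_y$ for $y\ne x$, but not at $v_x$. So the $m$ polynomials $F_x$ are linearly independent. They have degree at most $124$ in $D$ variables, and therefore $m\le\binom{D+124}{124}$. ∎

### 4.2. The 2-transitive groups

We use the classification of finite 2-transitive groups [Cam, §§7.3–7.4]. Suppose such a group has degree $m$ divisible by three and does not contain $A_m$. Then it is one of the following.

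- **(a)** A subgroup of $\mathrm{AGL}_d(3)$, with $m=3^d$.
- **(b)** A group with socle $\mathrm{PSL}_2(q)$, acting on the projective line, with $q\ge4$.
- **(c)** A group with socle $\mathrm{PSL}_d(q)$ for $d\ge3$, or $\mathrm{PSU}_3(q)$ for $q\ge3$, or ${}^2G_2(q)$ for $q\ge27$; or the group $A_7<\mathrm{PSL}_4(2)$ of degree $15$.
- **(d)** $\mathrm{Sp}_{2d}(2)$ with $d\ge3$, acting on the $2^{d-1}(2^d\pm1)$ quadratic forms of one type.
- **(e)** $M_{11}$ or $M_{12}$ of degree $12$, $M_{24}$ of degree $24$, or $Co_3$ of degree $276$.

Each group in (c) preserves a linear space, namely a projective space or a unital. Any two points lie on a unique line, every line has $k=q+1\ge3$ points, and $m\ge k^2-k+1$.

**Lemma 4.2.** *Let $g$ be an element of one of these groups that fixes exactly $n=m/3$ points. Then $g$ has order at most $7$, or $m\le276$. More precisely, $g$ has order at most $3$ in case (a) and at most $7$ in case (d). In case (b), $q\in\{5,8\}$.*

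*Proof.* In case (a), $g$ fixes an affine hyperplane pointwise, so it has order $2$ or $3$.

In case (b), an element fixing three points is conjugate to a field automorphism. So $g$ fixes at most $\sqrt q+1$ points, and at most two if $q$ is prime. Since $q+1=3n$, this forces $q\in\{5,8\}$.

In case (c), choose a point $y$ moved by $g$. A line containing two fixed points is invariant, and at most one invariant line passes through $y$. Counting along the lines through $y$ gives
$$n\le\frac{m-1}{k-1}+k-2.$$
If $k\ge5$, then $m/3<m/4+\sqrt m$, so $m<144$. If $k\le4$ and $m>28$, then we have a projective space over $\mathbb F_2$ or $\mathbb F_3$. The fixed set is then a union of at most $q-1$ projectivized eigenspaces. It contains a third of the points, so one eigenspace is a hyperplane. Thus $g$ has order at most $3$.

In case (d), the quadratic forms polarizing to the symplectic form make up an affine space of size $4^d$. Those fixed by $g$ form an affine subspace with at least $n\ge\frac7{48}4^d>4^d/8$ elements. So $g-1$ has rank at most two. The minimal polynomial of $g$ over $\mathbb F_2$ then has degree at most three, and $g$ has order at most $7$.

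In case (e), $m\le276$. ∎

*Proof of Theorem 1.2.* Proposition 3.2 gives the factorization. Take $m_0=\binom{31374}{124}$. If $m>m_0$, then $G$ is 2-transitive by Proposition 4.1. The image of $\mu$ has order greater than $m/125>7$. By Lemma 4.2, $G=A_m$. ∎

*Proof of Theorem 1.3.* By Lemma 3.3 and Corollary 3.5, it remains only to identify the 2-transitive group $G$. Put $\mu_j=\omega^j\mu$. Then $\mu_j$ fixes $\Omega_j$ pointwise and acts as an $n$-cycle on each of the other two thirds. In particular, $\mu$ has order $n$, and the image of $L$ in $G$ is $(\mathbb Z/n)^2$. Suppose $G\ne A_m$.

In case (a), Lemma 4.2 gives $n\le3$, so $m=9$.

In case (b), $q=5$ or $q=8$. If $q=5$, then $G=\mathrm{PSL}_2(5)$, because $G$ is even. If $q=8$, then $G=\mathrm{P\Gamma L}_2(8)$, because $\mu$ fixes three points.

In case (c), consider a line meeting two different thirds $\Omega_i$ and $\Omega_j$. Suppose it has two points in $\Omega_i$. Then it is preserved by $\mu_i$, so it contains $\Omega_j$. It is then preserved by $\mu_j$, so it contains $\Omega_i$. This gives $k\ge2m/3$, contrary to $m\ge k^2-k+1$.

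So such a line has at most one point in each third. It follows that $k=3$, and that $\Omega_0$ is a subspace of a projective space over $\mathbb F_2$. But $2^d-1=3(2^e-1)$ has no solution with $d\ge3$. So case (c) does not occur.

Case (d) does not occur, because there $n\ge12$.

In case (e) we use [ATLAS]. The group $Co_3$ has no element of order $92$. Elements of order $8$ in $M_{24}$ fix only two points. The Sylow 2-subgroups of $M_{11}$ are semidihedral of order $16$, so $M_{11}$ contains no $(\mathbb Z/4)^2$. Only $M_{12}$ remains. ∎

**Example 4.3.** The figure-eight knot group has index $12$ in $\Pi=\mathrm{PSL}_2(\mathbb Z[\omega])$. Reduction modulo $2$ maps $\Pi$ onto $\mathrm{SL}_2(4)\cong\mathrm{PSL}_2(5)$. It maps the knot group onto a dihedral subgroup of order $10$. The preimage of that subgroup is $\Gamma'$, so $m=6$ and $G=\mathrm{PSL}_2(5)$.

## 5. Sunada pairs

Two non-isometric manifolds $\mathbb H^3/\Gamma$ and $\mathbb H^3/\Gamma^*$ form a *Sunada pair* if they cover a common orbifold $\mathbb H^3/\Pi$ and the representations $\mathbb C[\Pi/\Gamma]$ and $\mathbb C[\Pi/\Gamma^*]$ are isomorphic. This is the hypothesis of Sunada's theorem [Su]. It implies the following.

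- The groups $\Gamma$ and $\Gamma^*$ have the same index in $\Pi$.
- Every subgroup of $\Pi$ has the same number of orbits on $\Pi/\Gamma$ as on $\Pi/\Gamma^*$.
- Each element of either group is conjugate in $\Pi$ into the other.

In particular, $\Gamma$ fixes no point of $\Pi/\Gamma^*$, since otherwise the two groups would be conjugate.

### 5.1. Proof of Theorem 1.4

Suppose that $M=\mathbb H^3/\Gamma$ belongs to a Sunada pair. Here $\Pi$ is again an arbitrary discrete group containing $\Gamma$.

By the remarks above, $P$ is transitive on $\Pi/\Gamma^*$, and $\Gamma^*$ is torsion-free and orientation-preserving. After conjugating $\Gamma^*$, we may assume that it contains $\mu$. So $\Gamma^*$ is toral, and $\operatorname{area}(T_{\Gamma^*})=A$.

Choose a unitary isomorphism $\Theta$ between the two representations. Since $\Gamma$ fixes no point of $\Pi/\Gamma^*$, Lemma 2.3 bounds every coordinate of $\Theta\delta_x$. Therefore
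$$1=\|\Theta\delta_x\|^2\le[\Pi:\Gamma]\Big(\frac{36}{A}\Big)^2\le\frac{12A}{\sqrt3/2}\cdot\frac{36^2}{A^2}<\frac{18{,}000}{A}.$$
This proves the first assertion.

For the second, suppose that $\Gamma$ has integral traces and that $\Gamma^*$ is also a knot group. By [Re], both are non-arithmetic. Inducing the representations, we may take $\Pi$ to be the commensurator $C$. Let $C^+$ be its orientation-preserving subgroup.

Suppose first that the cusp of $\mathbb H^3/C^+$ is not rigid. Then its linear parts lie in $\{\pm1\}$, so $\mu$ acts trivially on $C^+/\Gamma$. Hence $\Gamma$ is normal in $C^+$ and has at most two conjugates in $C$. The group $\Gamma^*$ lies in the union of these conjugates, and so in one of them. This is a contradiction.

Suppose instead that the cusp is rigid. By Hoffman's theorem [H2], $M$ covers an orientable orbifold with cusp $S^2(3,3,3)$. By Corollary 3.5(2), $\Gamma$ has equally many orbits with more than one point on $C/\Gamma$ and on $C/\Gamma^*$. The total numbers of orbits also agree, and $\Gamma$ fixes a point of $C/\Gamma$. So it fixes a point of $C/\Gamma^*$, again a contradiction. ∎

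### 5.2. Questions about sharpness

**Question 5.1.** Do the exceptions with $m=9$ or $m=12$ in Theorem 1.3 occur for some knot?

**Question 5.2.** Does Lemma 3.3 hold without the hypothesis on traces?

The proofs of Theorem 1.3 and of the second part of Theorem 1.4 use integrality only through that lemma. A positive answer to Question 5.2 would therefore extend both statements to all hyperbolic knots.

## References

[Ag] I. Agol, *Bounds on exceptional Dehn filling*, Geom. Topol. 4 (2000), 431–449.

[ATLAS] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, *Atlas of Finite Groups*, Oxford University Press, 1985.

[Ba] H. Bass, *Finitely generated subgroups of $GL_2$*, in The Smith Conjecture, Academic Press, 1984, 127–136.

[Cam] P. J. Cameron, *Permutation Groups*, Cambridge University Press, 1999.

[CDHMMW] E. Chesebro, J. DeBlois, N. R. Hoffman, C. Millichap, P. Mondal and W. Worden, *Dehn surgery and hyperbolic knot complements without hidden symmetries*, arXiv:2009.14765.

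[DGH] J. DeBlois, A. Gharagozlou and N. R. Hoffman, *Knot complements decomposing into prisms*, arXiv:2507.01263.

[DGS] P. Delsarte, J. M. Goethals and J. J. Seidel, *Spherical codes and designs*, Geom. Dedicata 6 (1977), 363–388.

[GR] S. Garoufalidis and A. W. Reid, *Constructing 1-cusped isospectral non-isometric hyperbolic 3-manifolds*, J. Topol. Anal. 10 (2018), 1–25.

[H1] N. R. Hoffman, *Small knot complements, exceptional surgeries and hidden symmetries*, Algebr. Geom. Topol. 14 (2014), 3227–3258.

[H2] N. R. Hoffman, *Cusp types of quotients of hyperbolic knot complements*, Proc. Amer. Math. Soc. Ser. B 9 (2022); arXiv:2001.05066.

[La] M. Lackenby, *Word hyperbolic Dehn surgery*, Invent. Math. 140 (2000), 243–282.

[Mar] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[MR] C. Maclachlan and A. W. Reid, *The Arithmetic of Hyperbolic 3-Manifolds*, Springer, 2003.

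[Mü] P. Müller, *Primitive monodromy groups of polynomials*, Contemp. Math. 186 (1995), 385–401.

[NR] W. D. Neumann and A. W. Reid, *Arithmetic of hyperbolic manifolds*, in Topology '90, de Gruyter, 1992, 273–310.

[Re] A. W. Reid, *Arithmeticity of knot complements*, J. London Math. Soc. (2) 43 (1991), 171–184.

[RW] A. W. Reid and G. S. Walsh, *Commensurability classes of 2-bridge knot complements*, Algebr. Geom. Topol. 8 (2008), 1031–1057.

[Su] T. Sunada, *Riemannian coverings and isospectral manifolds*, Ann. of Math. (2) 121 (1985), 169–186.
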